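\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{cors}[dfs]{Corollary}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\dK}{\mathsf{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[$\mathrm{K}$-theoretic rigidity without simplicity]{$\mathrm{K}$-theoretic rigidity without simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a unital separable nuclear $\Z$-stable C$^*$-algebra of real rank zero and stable rank one whose ideals satisfy the UCT. We prove that $A$ is determined among such algebras by its graded ordered $\K$-theory together with one class in an $\Ext^2$-group formed from that $\K$-theory. The ideal lattice is arbitrary, and no inductive limit decomposition is assumed. The extra class vanishes if $A$ has finitely many ideals, if $\K_1(A)=0$, or if the quotients of $A$ have torsion-free $\K$-theory. In particular, $A$ is AF if and only if $\K_0(A)$ is unperforated and $\K_1(A)=0$.
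\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A unital C$^*$-algebra has {\it stable rank one} if its invertible elements are dense, and {\it real rank zero} if the same holds within its self-adjoint part. Nuclear algebras with both properties are plentiful, and their ideal lattices can be very complicated. They include:
\begin{itemize}
\item AF algebras, and inductive limits of circle algebras (A$\mathbb{T}$ algebras) of real rank zero (\cite{El}).
\item The real rank zero approximately subhomogeneous (ASH) algebras classified in \cite{Ei} and \cite{DG}.
\item Extensions of one such algebra by another in which both boundary maps vanish (\cite{LR}).
\end{itemize}

The classification program began with Elliott's proposal that the graded ordered group $\K_*=\K_0\oplus\K_1$ should classify algebras of this kind, simple or not (\cite{El}). The simple case is now well understood. Toms, using a theorem of Winter, showed that for unital simple ASH algebras slow dimension growth is equivalent to absorption of the Jiang-Su algebra $\Z$, and deduced that $\K_*$ classifies these algebras when projections separate traces (\cite{To}). The ASH hypothesis has since been replaced by nuclearity and the UCT (see \cite{TWW}, \cite{CGSTW} and the references there). Moreover, $\Z$-stability is now known to be equivalent to strict comparison for all simple separable nuclear non-elementary algebras (\cite{O1}, \cite{EHSSTW}).

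The hypothesis of simplicity has been harder to remove. Kirchberg removed it for $\mathcal{O}_\infty$-stable algebras (\cite{Ki}, \cite{Ga2}). In real rank zero and stable rank one, Gong and Dadarlat-Loring found that $\K_*$ is not a complete invariant (\cite{Go}, \cite{DL}). Ordered $\K$-theory with coefficients repairs this for limits of particular building blocks (\cite{Ei}, \cite{DG}), but fails in turn for extensions and for general ASH algebras (\cite{AL}, \cite{AEGL}). The positive results known to us for non-simple algebras of this kind presuppose a special inductive limit or extension structure. Here we give a complete invariant for the following abstractly defined class:
\begin{quote}
$\mathcal{C}$ consists of the nonzero unital separable nuclear $\Z$-stable C$^*$-algebras of real rank zero and stable rank one, all of whose ideals satisfy the UCT.
\end{quote}
Ideals are always closed and two-sided. The UCT condition is automatic for ASH algebras.

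To describe the invariant, let $E$ be a C$^*$-algebra with distinguished ideals $E_1,E_2,\ldots$, and put $E_S=\bigcap_{i\in S}E_i$ for finite $S\subseteq\mathbb{N}$, with $E_\emptyset=E$. A {\it diagram} is a family of $\mathbb{Z}/2$-graded groups $M_S$ with compatible maps $M_T\to M_S$ for $S\subseteq T$. The main example is $\dK(E)=(\K_*(E_S))_S$. We write $M[1]$ for $M$ with the opposite grading, and $\Hom$ and $\Ext$ for the functors of the Abelian category of diagrams. A subscript $m$ means that only the sets $S\subseteq\{1,\ldots,m\}$ are used. The ideals $E_1,\ldots,E_m$ make $E$ a C$^*$-algebra over the finite space of subsets of $\{1,\ldots,m\}$, whose open sets are the upward closed families. Let $\KK^m$ denote Kirchberg's ideal-related $\KK$-theory over this space (\cite{Ki}, \cite{MN}). It is computed by the following theorem.

\begin{thms}[Bentmann, \cite{Be}]\label{uct}
Let $E$ be separable and nuclear. Suppose that $E$ and the ideals in the lattice generated by $E_1,\ldots,E_m$ satisfy the UCT, and that the $\K$-theory of each of these ideals injects into $\K_*(E)$. Then $\Ext^2_m(\dK(E),-)=0$, and for every separable $H$ with $m$ distinguished ideals there is a natural exact sequence
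\[
0\to\Ext^1_m(\dK(E),\dK(H)[1])\to\KK^m(E,H)\to\Hom_m(\dK(E),\dK(H))\to0.
\]
If $H$ satisfies the same hypotheses as $E$, then every lift of an isomorphism is invertible.
\end{thms}

For $A\in\mathcal{C}$, let $p_1=1,p_2,p_3,\ldots$ represent the equivalence classes of projections in $A$, and distinguish the ideals $I_i$ which they generate. The $\K$-theory of each ideal of $A$ injects into $\K_*(A)$. An element $(x,y)\in\K_*(A)$ is positive when $x$ is the class of a projection and $y$ lies in the $\K_1$-group of the corresponding ideal. The diagram $\dK(A)$ is therefore determined by the ordered group $\K_*(A)$ and $[1_A]$. By Theorem \ref{uct}, the projection of $\K_*(A)$ onto $\K_0(A)$ lifts to $\KK^m(A,A)$ for each $m$. The obstruction to choosing these lifts compatibly is a class
\[
\delta_A\in\Ext^2(\dK(A),\dK(A)[1]),
\]
defined in Section \ref{main}. It is a version of the obstruction class of Bentmann and Meyer (\cite{BM}). Our main result says that this class is all that $\K_*$ misses.

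\begin{thms}\label{class}
Let $A,B\in\mathcal{C}$, and let $\alpha:\K_*(A)\to\K_*(B)$ be a graded order isomorphism with $\alpha[1_A]=[1_B]$. Then $\alpha$ is induced by a $*$-isomorphism $A\to B$ if and only if it carries $\delta_A$ to $\delta_B$.
\end{thms}

\noindent
Often the group containing $\delta_A$ is zero, and Elliott's proposal holds as it was first made.

\begin{cors}\label{kstar}
Let $A,B\in\mathcal{C}$, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $A$ has finitely many ideals;
\item[(ii)] $\K_1(A)=0$;
\item[(iii)] $\K_*(A/I)$ is torsion-free for every ideal $I$ of $A$.
\end{enumerate}
Then every unit-preserving graded order isomorphism $\K_*(A)\to\K_*(B)$ is induced by a $*$-isomorphism.
\end{cors}

\noindent
Effros asked for an abstract characterization of AF algebras (\cite{Ef}). We obtain one in the unital $\Z$-stable case, for arbitrary ideal lattices.

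\begin{cors}\label{af}
A nonzero unital separable $\Z$-stable C$^*$-algebra $A$ is AF if and only if $A\in\mathcal{C}$, $\K_0(A)$ is unperforated, and $\K_1(A)=0$. An algebra $A\in\mathcal{C}$ is an A$\mathbb{T}$ algebra if and only if $\K_*(A)$ is unperforated.
\end{cors}

\noindent
Two further consequences are immediate.
\begin{itemize}
\item The analogue of Kirchberg's theorem holds in $\mathcal{C}$. An ideal-related $\KK$-equivalence over the primitive ideal space supplies compatible classes in all the groups $\KK^m$. If it induces a unit-preserving order isomorphism on $\K_0$, the algebras are therefore isomorphic (see Lemma \ref{delta}).
\item Let $A$ satisfy all the conditions defining $\mathcal{C}$ except perhaps $\Z$-stability, and let $\Q$ be the universal UHF algebra. Then $A\otimes\Q$ is an A$\mathbb{T}$ algebra. In particular $A$ is quasidiagonal, although it need not have a faithful trace.
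\end{itemize}
We do not determine which classes occur as $\delta_A$, nor do we treat algebras of nonzero real rank.

The proof follows the outline of Lin's classification of simple tracially AF algebras (\cite{L2}): split a map into a large finite-dimensional part and a small remainder, and control the remainder by stable uniqueness (\cite{DE}). Without simplicity, a remainder which is small in every tracial state may still contain a whole ideal. We are led to the following question.
\begin{quote}
How much of the identity map of $A$ factors through finite-dimensional algebras, if size is measured against every projection of $A$ at once?
\end{quote}
In Section \ref{fd} we show that all but an infinitesimal part does. In Section \ref{inf} we show that infinitesimal maps are stably classified by the groups $\KK^m$. The ideals of infinitesimals used there replace the trace-kernel ideal of \cite{MS}, \cite{S} and \cite{CGSTW}. They do not respect the intersections of ideals in $A$, and this is why we work over the space of all subsets of $\{1,\ldots,m\}$ rather than over the spectrum of $A$. Section \ref{main} completes the proofs.

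\section{Infinitesimal homomorphisms}\label{inf}

The aim of this Section is Proposition \ref{groth}, together with the comparison and absorption results needed to apply it.

We write $C_\infty=\ell^\infty(C)/c_0(C)$, and regard $C$ as the subalgebra of constant sequences. Square brackets denote Cuntz classes of positive elements, and $V(C)$ is the Murray-von Neumann semigroup. If $C$ has real rank zero and stable rank one, then $V(C)$ is cancellative and $\K_*(I)\to\K_*(C)$ is injective for each ideal $I$ (\cite{LR}). By the Mayer-Vietoris sequence, $I\mapsto\K_*(I)$ then preserves finite sums and intersections.

A map is {\it equivariant} if it takes the $i^{\mathrm{th}}$ distinguished ideal into the $i^{\mathrm{th}}$ distinguished ideal for all $i$, and {\it $m$-equivariant} if it does so for $i\le m$. A $*$-homomorphism $\theta:E\to\mathcal{M}(H)$ is {\it weakly $m$-equivariant} if $\theta(E_i)H\subseteq H_i$ for $i\le m$. We use three known facts about a separable nuclear algebra $E$.
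\begin{enumerate}
\item[(HB)] Let $\phi,\theta:E\to H$ be completely positive, with $\phi$ of order zero. If $\theta(a)$ lies in the ideal generated by $\phi(a)$ for every $a\ge0$, then $\theta$ is a point-norm limit of maps $\sum_{j=1}^kc_j^*\phi(\cdot)c_j$ with $c_j\in H$. (See \cite[Proposition 4.2]{KR} or \cite[Theorem 3.3]{Ga1}.)
\item[(K1)] If $H$ is separable and stable, then each element of $\KK^m(E,H)$ is represented by a pair of weakly $m$-equivariant $*$-homomorphisms $\theta',\theta:E\to\mathcal{M}(H)$ which agree modulo $H$.
\item[(K2)] For such $H$, let $\phi,\psi:E\to H$ be $m$-equivariant $*$-homomorphisms with the same class. Then there are a weakly $m$-equivariant $\theta:E\to\mathcal{M}(H)$ and a norm-continuous path of unitaries $w_t\in\M_2(\mathcal{M}(H))$, commuting with $\phi\oplus\theta$ modulo $\M_2(H)$, such that $w_0=1$ and $w_1(\phi\oplus\theta)w_1^*=\psi\oplus\theta$.
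\end{enumerate}
The last two are the Cuntz picture of $\KK^m$ and its description by operator homotopy and degenerate cycles; see \cite[Chapters 12 and 13]{Ga2}, and \cite{DE} for ordinary $\KK$-theory. For non-separable $H$ we define $\KK^m(E,H)$ as the direct limit over separable subalgebras $H'$, with ideals $H'\cap H_i$. Theorem \ref{uct} remains valid, since $\dK(E)$ is countable and countably many separable subalgebras always lie in another.

For the rest of this Section we fix the following data.
\begin{itemize}
\item An algebra $A\in\mathcal{C}$, and a space $X$ which is either a point or $(0,1)$. We put $E=\mathrm{C}_0(X)\otimes A$ and $E_i=\mathrm{C}_0(X)\otimes I_i$.
\item A unital algebra $B$ of real rank zero and stable rank one, each of whose separable subalgebras lies in a separable $\Z$-stable subalgebra.
\item Projections $q_1=1,q_2,\ldots$ in $B$, generating ideals $B_1,B_2,\ldots$.
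\end{itemize}
Set $D=(B\otimes\mathcal{K})_\infty$ and $D_i=(B_i\otimes\mathcal{K})_\infty$. Then $D$ has real rank zero and stable rank one, its projections are compared coordinatewise, and $\K_0(D_S)=\prod\K_0(B_S)/\bigoplus\K_0(B_S)$. By \cite{Ro}, $V(B)$ and hence $V(D)$ are almost unperforated: if $kx\le ly$ and $k>l$, then $x\le y$. Almost divisibility of Cuntz classes (\cite{Ro}) and real rank zero show that for $x\in V(B)$ and $l\in\mathbb{N}$ there is $y\in V(B)$ with
\begin{equation}\label{div}
ly\le x\le(l+1)y.
\end{equation}

\begin{dfs}
A projection $r$ is infinitesimal relative to a projection $q$ if $n[r]\le[q]$ for all $n\in\mathbb{N}$. Let $J_i$ be the ideal of $D$ generated by the projections which are infinitesimal relative to $q_i$. Put $J=J_1$, with distinguished ideals $J_i$.
\end{dfs}

\noindent
By almost unperforation, finite sums of infinitesimal projections are infinitesimal. Hence every projection of $J_i$ is infinitesimal relative to $q_i$. Clearly $J_i\subseteq D_i$.

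\begin{lms}\label{reindex}
Let $C\subseteq D_\infty$ be a separable subalgebra. There is a $*$-homomorphism $C\to D$ which fixes $C\cap D$ and maps $C\cap(J_i)_\infty$ into $J_i$ for every $i$.
\end{lms}

\begin{proof}
For each $i$, choose a sequence of projections in $(J_i)_\infty$ which acts as an approximate unit on $C\cap(J_i)_\infty$. Each of them lifts to a sequence of projections in $J_i$, and so is infinitesimal relative to $q_i$ in $D_\infty$. Enlarge $C$ to contain these projections, the $q_i$, and partial isometries witnessing these relations. Any $*$-homomorphism which fixes $C\cap D$ now has the second property too.

Such a map comes from the usual slow reindexing. Take a countable dense $\mathbb{Q}[i]$-$*$-subalgebra of $C$ which meets $C\cap D$ densely. Represent each of its elements $x$ by a double sequence $x^{(n)}_k\in B\otimes\mathcal{K}$ bounded by $\|x\|$, independent of the outer index $n$ if $x\in D$. If $n(k)\to\infty$ slowly enough, then $x\mapsto(x^{(n(k))}_k)_k$ respects each of the countably many algebraic relations. It is contractive, and so extends to $C$.
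\end{proof}

We refer to an application of this Lemma as {\it reindexing}. For instance, given projections $r_1,r_2,\ldots\in J_S$, reindexing $(r_1\oplus\cdots\oplus r_n)_n$ gives a projection of $J_S$ dominating them all. Thus each separable subset of $J_S$ lies in the ideal generated by one projection of $J_S$.

Direct sums are formed using isometries $s_1,s_2,\ldots\in\mathcal{M}(B\otimes\mathcal{K})$ with orthogonal ranges. For $*$-homomorphisms $\phi,\psi$ from a separable algebra into $D$, write $\phi\sim\psi$ if there is a contraction $v\in D$ with $v^*\phi(\cdot)v=\psi$ and $v\psi(\cdot)v^*=\phi$. In this case $\phi(\cdot)v=v\psi(\cdot)$. By reindexing, it is enough to satisfy these equations approximately on finite sets. In particular, if $\phi$ and $\psi$ have orthogonal ranges, then $\phi+\psi\sim\phi\oplus\psi$. The usual rotation of $2\times2$ matrices shows that equivalent $m$-equivariant maps into $D$, or into $J$, have the same $\KK^m$-class.

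\begin{lms}\label{kth}
For each finite $S\subseteq\mathbb{N}$, the following hold:
\begin{enumerate}
\item[(i)] $\K_1(J_S)=\K_1(D_S)$;
\item[(ii)] each element of $\K_0(D_S)$ is congruent modulo $\K_0(J_S)$ to $\lambda(1)$ for some homomorphism $\lambda:\mathbb{Q}\to\K_0(D_S)$;
\item[(iii)] $\K_0(D_S)/\K_0(J_S)$ is a rational vector space.
\end{enumerate}
\end{lms}

\begin{proof}
We may assume that $1\in S$. Let $e=(e_n)$ be a projection in $D_S$, with each $e_n$ a projection in $B_S\otimes\mathcal{K}$. Choose $c_n\in\mathbb{N}$ with $[e_n]\le c_n[q_i]$ for $i\in S$, and a multiple $l_n$ of $n!$ larger than $nc_n$. By (\ref{div}) there are projections $r_n\le e_n$ with
\[
l_n[r_n]\le[e_n]\le(l_n+1)[r_n].
\]
Almost unperforation gives $n[r_n]\le[q_i]$ for $i\in S$, so $r=(r_n)$ lies in $J_S$.

(i) A class in $\K_1(D_S)$ is represented by a unitary $u=(u_n)$ in some corner $eDe$ as above. As $r_n$ is full in $e_n(B\otimes\mathcal{K})e_n$ and the stable rank is one, there is a unitary $w_n$ in the corner of $r_n$ such that $u_n(w_n+e_n-r_n)^*$ is homotopic to $e_n$. By \cite{L1}, such a unitary is a limit of unitaries with finite spectrum, so the homotopies can be chosen with uniformly bounded length. Hence $u$ has the class of $(w_n)\in rDr\subseteq J_S$.

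(ii) It suffices to treat $[e]$. Put $\lambda(t)=(tl_n[r_n])_n$, which makes sense for large $n$. Then $0\le[e]-\lambda(1)\le[r]$.

(iii) The quotient is divisible by (ii). Suppose that $x=[e']-[e'']$ and that $kx\in\K_0(J_S)$ for some $k\geq1$. Construct $r$ from $e=e'\oplus e''$, and choose a projection $g\in J_S$ with $[r]\le[g]$ and $-[g]\le kx\le[g]$. For large $n$, with $L=l_n+1$, we have
\[
(Lk+1)[e'_n]\le Lk[e''_n]+2L[g_n]\le Lk([e''_n]+2[g_n]).
\]
Thus $x\le2[g]$, and by symmetry $-2[g]\le x$. So $x\in\K_0(J_S)$.
\end{proof}

\begin{props}\label{compare}
Let $m\in\mathbb{N}$.
\begin{enumerate}
\item[(i)] $\Ext^1_m(\dK(E),N)=0$ for every diagram $N$ of rational vector spaces.
\item[(ii)] The map $\KK^m(E,J)\to\KK^m(E,D)$ is injective. Its image consists of the classes which take $\K_0(E_S)$ into $\K_0(J_S)$ for all $S\subseteq\{1,\ldots,m\}$.
\end{enumerate}
\end{props}

\begin{proof}
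All indices in this proof are at most $m$. The subspaces $M_S=\K_*(E_S)\otimes\mathbb{Q}$ of $\K_*(E)\otimes\mathbb{Q}$ generate a distributive lattice, since ideals do. Choose a graded complement $W_S$ of $\sum_{i\notin S}M_{S\cup\{i\}}$ in $M_S$. By downward induction, $M_S=\sum_{T\supseteq S}W_T$. This sum is direct. Indeed, if $\sum w_T=0$ and $T$ is minimal with $w_T\neq0$, then
\[
w_T\in M_T\cap\sum_{i\notin T}M_{\{i\}}=\sum_{i\notin T}M_{T\cup\{i\}},
\]
a contradiction. So a morphism from $M$ to a diagram $N$ is the same as an arbitrary family of homomorphisms $W_S\to N_S$. In particular $M$ is projective among diagrams of rational vector spaces, and (i) follows.

Now take $N=\dK(D)/\dK(J)$, which is rational by Lemma \ref{kth}. A morphism $\dK(E)\to N[1]$ factors through $M$. By Lemma \ref{kth}(ii), applied to a basis of each $W_S$, it lifts to $\dK(D)[1]$. The long exact sequence and (i) now show that
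\[
\Ext^1_m(\dK(E),\dK(J)[1])\to\Ext^1_m(\dK(E),\dK(D)[1])
\]
is bijective. Since $\dK(J)\to\dK(D)$ is injective, and bijective on $\K_1$, part (ii) follows from Theorem \ref{uct}.
\end{proof}

Call a $*$-homomorphism $\Phi:E\to D$ {\it large} if $q_i$ lies in the ideal generated by $\Phi(f\otimes p_i)$ for every $i$ and every nonzero $f\in\mathrm{C}_0(X)_+$. The next Lemma plays the role of property (SI) of \cite{MS}.

\begin{lms}\label{absorb}
Let $\Phi:E\to D$ be large, and let $\theta:E\to J$ be an equivariant $*$-homomorphism. Then $\Phi\sim\theta\oplus\Phi'$ for some $*$-homomorphism $\Phi':E\to D$.
\end{lms}

\begin{proof}
Fix countably many nonzero $f\in\mathrm{C}_0(X)_+$ whose open supports form a base for $X$. Each ideal of $E$ is generated by those of the elements $f\otimes p_i$ which it contains. Choose a separable subalgebra $D_0\subseteq D$, containing $\Phi(E)$ and the $q_i$, such that $q_i$ lies in the ideal of $D_0$ generated by $\Phi(f\otimes p_i)$ for all these $f$ and all $i$. Then $D_0$ lies in a corner $eDe$, and there is a unital copy of $\Z$ in $eDe\cap D_0'$. Choose also projections $r_i\in J_i$ whose ideals contain $\theta(E_i)$.

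Let $\mu_n:\M_n\to\Z$ be completely positive of order zero and norm one, and put $b_n=\mu_n(e_{11})$. Fix $n$ and $i$. Since $(b_n-1/2)_+$ is full in $\Z$, the hereditary subalgebra of $(b_n-1/2)_+q_i$ contains a projection $g$ with $[q_i]\le L[g]$ for some $L$. Then $(L+1)[r_i]\le L[g]$, so $[r_i]\le[g]$. As $gb_nq_ig\ge g/2$, we have $r_i=x^*b_nq_ix$ for some $x$ of norm at most $\sqrt2$.

Put $b=(b_n)\in D_\infty$. By the norm bound, $r_i$ lies in the ideal of $D_\infty$ generated by $bq_i$, and hence in the one generated by $b\Phi(f\otimes p_i)$. It follows that $\theta(a)$ lies in the ideal generated by $b\Phi(a)$ for every $a\in E_+$. By (HB), $\theta$ is a limit of maps $\sum_{j=1}^kc_j^*b\Phi(\cdot)c_j$. The elements $y_j=(\mu_n^{1/2}(e_{j1}))_n$ commute with $\Phi(E)$ and satisfy $y_j^*y_l=\delta_{jl}b$. So this sum equals $c^*\Phi(\cdot)c$, where $c=\sum y_jc_j$. Multiplying $c$ on the left by the image of a suitable element of an approximate unit of $E$, we can make its norm at most $1+\epsilon$.

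Passing to coordinates and reindexing, we obtain a contraction $c\in D$ with $c^*\Phi(\cdot)c=\theta$. Since $\theta$ is multiplicative, $c^*\Phi(a)^*(1-cc^*)\Phi(a)c=0$, whence $\Phi(a)c=c\theta(a)$. Thus $cc^*$ commutes with $\Phi(E)$, and $\Phi$ is the orthogonal sum of the $*$-homomorphisms $c\theta(\cdot)c^*\sim\theta$ and $\Phi'=(1-cc^*)\Phi(\cdot)$.
\end{proof}

In the next two results we assume that
\begin{equation}\label{qd}
\mathrm{C}_0(X)\otimes A/I\ \text{ is quasidiagonal for every ideal $I$ of $A$.}
\end{equation}
For $X=(0,1)$ this holds by \cite{V}. For a point it will be proved in Section \ref{fd}.

\begin{lms}\label{mult}
Assume (\ref{qd}). Let $H\subseteq J$ be a separable subalgebra, and let $\theta:E\to\mathcal{M}(H)$ be weakly $m$-equivariant. There are an $m$-equivariant $*$-homomorphism $\sigma:E\to J$ and a contraction $c\in J$ such that
\[
c^*cx=x\quad\text{and}\quad\sigma(a)cx=c\theta(a)x,\qquad\forall a\in E,\ x\in H.
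\]
\end{lms}

\begin{proof}
For $1\in S\subseteq\{1,\ldots,m\}$, put $E^S=E/\sum_{i\le m,\,i\notin S}E_i$, and choose a projection $r_S\in J_S$ whose ideal contains $H_S$. By (\ref{qd}) there are asymptotically multiplicative and asymptotically isometric completely positive contractions from $E^S$ to matrix algebras. Map these matrix algebras into $J_S$ so that rank one projections become equivalent to $r_S$. This gives a $*$-homomorphism $E^S\to(J_S)_\infty$ under which each nonzero element generates an ideal containing $r_S$. The last property survives reindexing, since it need only be witnessed for countably many nonzero elements, chosen so that each nonzero ideal of $E^S$ contains one of them. We obtain $\tau_S:E^S\to J_S$. The direct sum $\tau:E\to J$ of the $\tau_S$ is $m$-equivariant.

We claim that $\theta(a)H$ lies in the ideal generated by $\tau(a)$. That ideal contains $H_S$ whenever $a$ is nonzero in $E^S$. Let $\pi$ be an irreducible representation of $H$ which kills all these $H_S$, and put $T=\{i\le m\mid\pi(H_i)\ne0\}$. Since $\ker\pi$ is prime, $\pi(H_T)\ne0$. So $a$ vanishes in $E^T$, and
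\[
\theta(a)H\subseteq\sum_{i\le m,\,i\notin T}H_i\subseteq\ker\pi.
\]
This proves the claim.

Let $(h_n)$ and $(e_n)$ be approximate units of $H$ and $E$. By (HB) there are finite multiples $\sigma_n$ of $\tau$ and elements $d_n\in J$ such that $d_n^*\sigma_n(\cdot)d_n$ is within $1/n$ of $h_n\theta(\cdot)h_n$ on $e_n^2$, and on $e_nae_n$ for the first $n$ terms $a$ of a dense sequence. In $J_\infty$, put $\sigma'=(\sigma_n)$, $h=(h_n)$ and $d=(\sigma_n(e_n)d_n)$. Then $d^*d\le h^2$. Set
\[
\sigma=\sigma'\oplus0,\qquad c=s_1d+s_2(h^2-d^*d)^{1/2}.
\]
We have $c^*c=h^2$ and $c^*\sigma(a)c=(h_n\theta(a)h_n)_n$. As $h$ is a unit for $H$, expanding $y^*y$ shows that $y=\sigma(a)cx-c\theta(a)x$ is zero. Now reindex.
\end{proof}

\begin{props}\label{groth}
Assume (\ref{qd}).
\begin{enumerate}
\item[(i)] Let $\phi,\psi:E\to J$ be equivariant $*$-homomorphisms with the same class in $\KK^m(E,J)$ for all $m$. Then $\phi\oplus\theta\sim\psi\oplus\theta$ for some equivariant $*$-homomorphism $\theta:E\to J$.
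\item[(ii)] Every element of $\varprojlim_m\KK^m(E,J)$ has the form $[\phi]-[\theta]$ for equivariant $*$-homomorphisms $\phi,\theta:E\to J$.
\end{enumerate}
\end{props}

\begin{proof}
We first prove both statements for a fixed $m$ and $m$-equivariant maps. For separable $H_0\subseteq J$, the closed span of the sets $s_kH_0s_l^*$ is a copy of $H_0\otimes\mathcal{K}$ in $J$, with the corresponding ideals. We may therefore work with stable separable subalgebras $H\subseteq J$.

Given $H,\theta,\sigma,c$ as in Lemma \ref{mult}, form the split extension
\[
R=\{(a,y)\in E\oplus\mathcal{M}(H)\mid y-\theta(a)\in H\},
\]
with $R_i$ defined by $a\in E_i$ and $y-\theta(a)\in H_i$. The Lemma says that
\[
\Omega(a,y)=\sigma(a)+c(y-\theta(a))c^*
\]
is an $m$-equivariant $*$-homomorphism $R\to J$ whose restriction to $H$ is equivalent to the inclusion. A pair $(\theta',\theta)$ as in (K1) gives two $m$-equivariant splittings $j',j:E\to R$. By split exactness, its class becomes $[j']-[j]$ in $\KK^m(E,R)$, and so becomes $[\Omega j']-[\Omega j]$ in $\KK^m(E,J)$. This is (ii) for fixed $m$.

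Next let $\phi,\psi:E\to H$ have the same class, and take $\theta$ and $w_t$ from (K2). Let $C\subseteq\M_2(\mathcal{M}(H))$ be a separable unital subalgebra containing $\M_2(H)$, the $w_t$, and the range of $\phi\oplus\theta$. A quasicentral approximate unit of $\M_2(H)$ defines $h\in C_\infty\cap C'$, and so a $*$-homomorphism
\[
\chi:\mathrm{C}([0,1],C)\to C_\infty,\qquad f\otimes y\mapsto f(h)y.
\]
On functions with values in $\M_2(H)$, this is evaluation at $1$. Hence $\chi(w)$ conjugates $\phi\oplus\theta$ to $\psi\oplus\theta$, and it lies in $1+\M_2(H)_\infty$ because $w_0=1$. Regard $\M_2(H)$ as a subalgebra of $J$, and apply the map $\Omega$ associated with $0\oplus\theta$. We find that $\sigma+c(\phi\oplus0)c^*$ and $\sigma+c(\psi\oplus0)c^*$ are approximately unitarily equivalent. Both sums are orthogonal, so $\phi\oplus\sigma\sim\psi\oplus\sigma$. This is (i) for fixed $m$.

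For (i) itself, choose such a map $\sigma_m$ for each $m$. The sequence $(\sigma_m)$ takes $E_i$ into $(J_i)_\infty$ for every $i$. Reindex it together with the contractions implementing the equivalences.

For (ii), write the $m^{\mathrm{th}}$ component as $[\phi_m]-[\theta_m]$ with $m$-equivariant maps. For $n\ge m$, compatibility gives $m$-equivariant maps $\sigma_{m,n}$ with
\[
\phi_m\oplus\theta_n\oplus\sigma_{m,n}\sim\phi_n\oplus\theta_m\oplus\sigma_{m,n}.
\]
Form sequences in $n$, and reindex simultaneously for all $m$. The sequences $(\phi_n)$ and $(\theta_n)$ become equivariant maps $\phi$ and $\theta$. For each $m$ there is an $m$-equivariant $\sigma_m$ with $\phi_m\oplus\theta\oplus\sigma_m\sim\phi\oplus\theta_m\oplus\sigma_m$. Thus $[\phi]-[\theta]=[\phi_m]-[\theta_m]$ in $\KK^m(E,J)$.
\end{proof}

\section{Finite-dimensional summands}\label{fd}

Throughout this Section, $A\in\mathcal{C}$.

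\begin{dfs}
A positive element $k\in A_\infty\cap A'$ is matricial if there are finite-dimensional subalgebras $F_n\subseteq A$ with $kA\subseteq\prod F_n/\bigoplus F_n$.
\end{dfs}

\noindent
We will produce a matricial projection with infinitesimal complement. Two standard tools are needed. First, there are isomorphisms $\beta_n:A\otimes\Z\to A$ with $\beta_n(a\otimes1)\to a$, so matricial elements may be constructed in $(A\otimes\Z)_\infty\cap(A\otimes1)'$. Second, an order zero map from a finite-dimensional algebra into an algebra of real rank zero is a limit of order zero maps whose ranges lie in finite-dimensional subalgebras (\cite{W1}).

\begin{lms}\label{cone}
There are $C_0\in\mathbb{N}$ and positive contractions $k,k'\in A_\infty\cap A'$ such that $k$ is matricial, $kk'=k'$, and $[p]\le C_0[k'p]$ for every projection $p\in A$.
\end{lms}

\begin{proof}
Every separable nuclear $\Z$-stable algebra has finite nuclear dimension (\cite{O2}).\footnote{This is our only use of \cite{O2}. Without it, the results hold with finite nuclear dimension added to the definition of $\mathcal{C}$.} So there are $d\in\mathbb{N}$, finite-dimensional algebras $F_n^j$, completely positive contractions $\psi_n^j:A\to F_n^j$, and order zero contractions $\phi_n^j:F_n^j\to A$ such that $\sum_{j=0}^d\phi_n^j\psi_n^j\to\mathrm{id}_A$ pointwise. The completely positive maps $(\phi_n^j\psi_n^j)_n:A\to A_\infty$ add up to the inclusion. By Arveson's Radon-Nikodym theorem, they have the form $a\mapsto h_ja$ with $h_j\in A_\infty\cap A'$ positive and $\sum h_j=1$.

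Choose orthogonal nonzero positive contractions $z_0,\ldots,z_d\in\Z$. The maps $\sum_j\phi_n^j\otimes z_j$ on $\bigoplus_jF_n^j$ have order zero, so $k_0=\sum h_j\otimes z_j$ is matricial. It is also full in $(A\otimes\Z)_\infty\cap(A\otimes1)'$. Thus $[1]\le C_0[(k_0-\eta)_+]$ in this commutant for some $C_0$ and some $\eta>0$. Take $k=\min(k_0/\eta,1)$ and $k'=(k_0-\eta)_+$.
\end{proof}

To replace $k$ by a projection we use the patching of cones introduced by Tikuisis, White and Winter (\cite{TWW}). Section \ref{inf} takes the place of their stable uniqueness theorem, which requires full maps.

\begin{props}\label{patch}
There are $C_1\in\mathbb{N}$, integers $d_n$, and finite-dimensional subalgebras $F_n\subseteq A\otimes\M_{d_n}$ whose units define a projection $f\in\prod(A\otimes\M_{d_n})/\bigoplus(A\otimes\M_{d_n})$ with the following properties:
\begin{enumerate}
\item[(i)] $f$ commutes with $A\otimes1$, and $f(A\otimes1)\subseteq\prod F_n/\bigoplus F_n$;
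\item[(ii)] $[p\otimes1]\le C_1[f(p\otimes1)]$ for every projection $p\in A$.
\end{enumerate}
\end{props}

\begin{proof}
We work in $\mathcal{A}=(A\otimes\Q)_\infty$, and write $a$ for $a\otimes1$ and for its diagonal amplifications.

\vspace{2mm}\noindent
{\bf Step I: spreading the spectrum.} Let $z\in\Q$ be a positive contraction whose distribution under the trace is Lebesgue measure on $[0,1]$. With $k$ as in Lemma \ref{cone}, put
\[
t=(k\otimes1+1\otimes z-1)_+.
\]
Let $p\in A$ be a projection and let $g\in\mathrm{C}[0,1]_+$. We claim that
\begin{align}
[g(t)p]&\le\tfrac8N[p]&&\text{if $\{g>0\}$ lies in a subinterval of $(0,1)$ of length $\tfrac1N\le\tfrac14$,}\label{upper}\\
\lambda[p]&\le C_0[g(t)p]&&\text{if $\{g>0\}$ has measure greater than $\lambda\in\mathbb{Q}_{>0}$.}\label{lower}
\end{align}
For (\ref{upper}), let $(\chi_l)$ be the partition of unity on $[0,1]$ by tent functions with supports of length at most $2/N$. On the support of $\chi_l(k)g(t)$, the variable $z$ is confined to an interval of length $3/N$. So $\chi_l(k)g(t)p\precsim\chi_l(k)p\otimes e$, where $e\in\Q$ is a projection of trace $4/N$. Now sum over even and odd $l$ separately. For (\ref{lower}), note that $g(t)(k'\otimes1)=k'\otimes g(z)$, and that $g(z)$ dominates a projection of trace $\lambda$.

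The group $\K_0(A\otimes\Q)$ is a rational dimension group. By \cite{EHS} and cancellation, there is a unital $\Q$-stable AF subalgebra $C\subseteq A\otimes\Q$ whose inclusion is an order isomorphism on $\K_0$. Every finite-dimensional subalgebra of $A\otimes\Q$ is unitarily conjugate to a subalgebra of $C$. Since $k$ is matricial and $t$ vanishes where $k$ does, there is a unitary $w\in\mathcal{A}$ such that
\[
B:=w^*C_\infty w\ \text{ contains $g(t)a$ for all $g\in\mathrm{C}_0(0,1]$ and $a\in A$.}
\]
The map $V(B)\to V(\mathcal{A})$ is an isomorphism and $B$ has real rank zero. Hence (\ref{upper}) and (\ref{lower}) hold in $B$ when $g(0)=0$. Choose projections $q_i\in B$ equivalent to the $p_i$. We apply Section \ref{inf} to this $B$, with $X=(0,1)$.

\vspace{2mm}\noindent
{\bf Step II: exchanging one cone at a time.} For $N\ge4$ and $0\le j\le N$, put
\[
T_j=t^{\oplus j}\oplus(1-t)^{\oplus(N-j)}\in\M_N(\mathcal{A}).
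\]
For $g\in\mathrm{C}_0(0,1)$ and $1\le j\le N$, let $g^{N,j}$ be its copy rescaled to $(\frac{j-1}N,\frac jN)$. Define $*$-homomorphisms $E\to B\otimes\mathcal{K}$ by
\[
\pi_{N,j}(g\otimes a)=g^{N,j}(t)a,\qquad\pi'_{N,j}(g\otimes a)=g^{N,j}(1-t)a,
\]
\[
\Phi_{N,j}=\pi_{N,j}^{\oplus(j-1)}\oplus(\pi'_{N,j})^{\oplus(N-j)}.
\]
Listing the pairs $(N,j)$ in a sequence, we obtain $\pi,\pi',\Phi:E\to D$. By (\ref{upper}), $\pi$ and $\pi'$ are equivariant maps into $J$. The map $\Phi$ is large. Indeed, for nonzero $g\ge0$ and $\epsilon=\|g\|/2$, inequality (\ref{lower}) gives $\lambda>0$, independent of $(N,j)$, with
\[
\tfrac{N-1}{N}\lambda[q_i]\le C_0[(\Phi_{N,j}(g\otimes p_i)-\epsilon)_+].
\]

Here each $\K_0(D_S)$ is a rational vector space, and $\K_1(D)=0$ because $C$ is AF. By Theorem \ref{uct} and Proposition \ref{compare}(i), a class in $\KK^m(E,D)$ is determined by the map it induces into $\K_0(D)=\prod\K_0(B)/\bigoplus\K_0(B)$. Each $\pi_{N,j}$ and $\pi'_{N,j}$ factors through a cone over $A$, so $\pi$ and $\pi'$ induce zero. By Proposition \ref{compare}(ii), their classes agree in every $\KK^m(E,J)$. Proposition \ref{groth}(i) and Lemma \ref{absorb} now give $\pi\oplus\Phi\sim\pi'\oplus\Phi$.

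In coordinates, this provides contractions $v_j=v_{N,j}\in\M_N(B)$ such that
\begin{equation}\label{swap}
\begin{gathered}
g^{N,j}(T_j)av_j\approx v_jg^{N,j}(T_{j-1})a,\\
v_j^*g^{N,j}(T_j)v_j\approx g^{N,j}(T_{j-1}),\qquad v_jv_j^*g^{N,j}(T_j)\approx g^{N,j}(T_j).
\end{gathered}
\end{equation}
Here and below, $\approx$ means that for fixed $g$ and $a$ the difference tends to zero as $N\to\infty$, uniformly in $j$.

\vspace{2mm}\noindent
{\bf Step III: the projection.} Let $g_0,\ldots,g_N$ be the partition of unity by tent functions centred at the points $j/N$, and put $h_j=(g_{j-1}g_j)^{1/2}$. The functions $h_j$, $h_j^2$, $g_jh_j$ and $g_{j-1}h_j$ are rescaled copies of fixed elements of $\mathrm{C}_0(0,1)$, so (\ref{swap}) applies to them. Let $P\in\M_{N+1}(\M_N(B))$ be the self-adjoint tridiagonal matrix with
\[
P_{j,j}=g_j(T_j),\qquad P_{j,j-1}=h_j(T_j)v_j.
\]
The two extreme diagonal entries do lie in $\M_N(B)$, since $g_0(1-t)$ and $g_N(t)$ vanish at $t=0$. From (\ref{swap}), with $g_{-1}=g_{N+1}=0$, we get
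\begin{align*}
(P^2)_{j,j}&\approx(g_j^2+g_jg_{j-1}+g_jg_{j+1})(T_j)=P_{j,j},\\
(P^2)_{j,j-1}&\approx((g_j+g_{j-1})h_j)(T_j)v_j=P_{j,j-1},\\
(P^2)_{j+1,j-1}&\approx v_{j+1}(h_{j+1}h_j)(T_j)v_j=0.
\end{align*}
These matrices have bounded band width, so $P^2\approx P$. In the same way $Pa\approx aP$ for $a\in A$, and the distance from $Pa$ to the matrices over $B$ tends to zero.

Let $p\in A$ be a projection. For large $N$, there is a projection $\tilde p$ close to $Pp$. The compression of $Pp$ to the blocks with even index is $\bigoplus_{j\text{ even}}g_j(T_j)p$. Hence $\tilde p$ dominates $\bigoplus_{j\text{ even}}(g_j-1/2)_+(T_j)p$. This has at least $N^2/2$ diagonal entries, and (\ref{lower}) applies to each with $\lambda=1/(3N)$. Therefore
\begin{equation}\label{size}
6N[p]\le36C_0[\tilde p].
\end{equation}

It remains to fit $P$ into $6N\times6N$ matrices. Choose continuous $\tilde g_j:[0,1]\to[0,1]$ equal to $1$ on the support of $g_j$ and zero outside $(\frac{j-3/2}N,\frac{j+3/2}N)$. Put $G=\bigoplus_j\tilde g_j(T_j)$. Then $GP\approx P$. Label each diagonal entry of $G$ by the residue of $j$ modulo $3$, its position within the block, and whether it is a function of $t$ or of $1-t$. There are $6N$ labels, and different entries with the same label are orthogonal. Let $W$ be the $6N\times N(N+1)$ matrix obtained from $G^{1/2}$ by moving each diagonal entry to the row given by its label. Then $W^*W=G$, and the entries of $W$ commute with $A$.

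Now fix a finite subset of $A$ and a tolerance. Take $N$ large, and then pass to a sufficiently late coordinate of $\mathcal{A}$. There $P$ is close to a projection in a matrix algebra over an AF algebra. The elements $Pa$, for $a$ in the finite set, are close to a finite-dimensional algebra with that projection as its unit. Conjugate this algebra by a partial isometry close to $WP$. The result is a finite-dimensional subalgebra of $\M_{6N}(A\otimes\Q)$, which we may perturb into some $A\otimes\M_d$. It satisfies (i) up to the given tolerance. By (\ref{size}), it satisfies (ii) with $C_1=36C_0$ for the projections in the finite set. Letting the finite set grow and the tolerance shrink completes the proof.
\end{proof}

The remaining argument adapts Winter's exhaustion technique (\cite{W1}, \cite{W2}).

\begin{thms}\label{taf}
There is a matricial projection $f\in A_\infty\cap A'$ such that $(1-f)p$ is infinitesimal relative to $p$ for every projection $p\in A$. Moreover, every quotient of $A$ is quasidiagonal.
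\end{thms}

\begin{proof}
Take $d_n$, $F_n$ and $f=(f_n)$ from Proposition \ref{patch}. Choose order zero contractions $\gamma_n:\M_{d_n}\to\Z$ with $\gamma_n(1)$ of trace close to one, so that $[1]\le2[(\gamma_n(1)-1/2)_+]$. Perturb the restriction of $\mathrm{id}\otimes\gamma_n$ to $F_n$ by at most $1/n$ to an order zero contraction $\Gamma_n$ with range in a finite-dimensional subalgebra of $A\otimes\Z$. With $\Gamma=(\Gamma_n)$ and $h=\Gamma(f)$, we have $h(a\otimes1)=\Gamma(f(a\otimes1))$.

Let $g_n$ be the spectral projection of $\Gamma_n(f_n)$ for $[1/4,1]$. Then $g=(g_n)$ equals $yh$, where $y$ is positive, commutes with the range of $\Gamma$, and comes from the same finite-dimensional algebras. So
\[
g(a\otimes1)=y\,\Gamma(f(a\otimes1)).
\]
This is self-adjoint when $a$ is, so $g$ commutes with $A\otimes1$ and is matricial. The order zero map $\Gamma'=(\mathrm{id}\otimes(\gamma_n-1/4)_+)_n$ preserves Cuntz comparison, and $\Gamma'(f)=(h-1/4)_+\le g$. Hence
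\[
[p\otimes1]\le2[\Gamma'(p\otimes1)]\le2C_1[\Gamma'(f(p\otimes1))]\le2C_1[g(p\otimes1)].
\]
We thus have a matricial projection $g\in A_\infty\cap A'$ and a constant $C$ with $[p]\le C[gp]$ for all projections $p\in A$.

We construct matricial projections $e_l$, starting with $e_0=0$, such that
\[
l[(1-e_l)p]\le C[e_lp]
\]
for all projections $p\in A$. Given $e_l$, pass to a rapid subsequence $g'$ of $g$. We can arrange that $g'$ commutes with $R=\mathrm{C}^*(A,e_l)$, that $g'R$ comes from a sequence of finite-dimensional subalgebras, and that $[r]\le C[g'r]$ for all projections $r\in R$. Cutting down these subalgebras shows that $(1-e_l)g'$ is matricial. A small perturbation makes the finite-dimensional algebras for $e_l$ and $(1-e_l)g'$ orthogonal, so $e_{l+1}=e_l+(1-e_l)g'$ is matricial. Furthermore,
\begin{align*}
(l+1)[(1-e_{l+1})p]&\le l[(1-e_l)p]+[(1-e_l)p]\\
&\le C[e_lp]+C[g'(1-e_l)p]=C[e_{l+1}p].
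\end{align*}
A diagonal sequence gives a matricial projection $f$ with $l[(1-f)p]\le C[p]$ for all $l$ and $p$. By almost unperforation, $(1-f)p$ is infinitesimal relative to $p$.

The $*$-homomorphism $a\mapsto fa$ kills no nonzero projection, so it embeds $A$ in an algebra of the form $\prod F_n/\bigoplus F_n$. Being nuclear, $A$ is quasidiagonal. The same applies to each nonzero quotient of $A$, as it belongs to $\mathcal{C}$.
\end{proof}

\section{Proof of Theorem \ref{class}}\label{main}

Let $A,B\in\mathcal{C}$, and let $\alpha$ be as in Theorem \ref{class}. Choose projections $q_i\in B$ with $[q_i]=\alpha[p_i]$. They represent all classes of projections in $B$, and $\alpha$ gives an isomorphism $\dK(A)\to\dK(B)$.

We first define $\delta_A$, approximating by finite spaces as in \cite{DM}. Let $P_S$ be the diagram equal to $\mathbb{Z}$ at the subsets of $S$ and zero elsewhere. Morphisms from $P_S$ or $P_S[1]$ to a diagram $N$ correspond to homogeneous elements of $N_S$, so these diagrams are projective generators. The restriction of $P_S$ to subsets of $\{1,\ldots,m\}$ is $P_{S\cap\{1,\ldots,m\}}$. Thus a resolution $P_\bullet$ of $\dK(A)$ by sums of generators restricts to a projective resolution for each $m$. In each degree, the tower $\Hom_m(P_\bullet,N)$ is a product of eventually constant towers. Its limit is $\Hom(P_\bullet,N)$ and its $\varprojlim^1$ vanishes. Since $\Ext^2_m(\dK(A),N)=0$, the Milnor sequence gives
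\begin{equation}\label{milnor}
\Ext^2(\dK(A),N)\cong{\varprojlim_m}^1\,\Ext^1_m(\dK(A),N).
\end{equation}

In Theorem \ref{uct}, the $\Ext^1_m$-class of an element which vanishes on $\K$-theory is the extension given by the $\K$-theory of its mapping cone. These sequences are therefore compatible with Kasparov products and with the forgetful maps $\KK^{m+1}\to\KK^m$. Given a morphism $\beta:\dK(A)\to\dK(B)$, choose lifts $\kappa_m\in\KK^m(A,B)$. The differences $\kappa_m-\kappa_{m+1}$, formed in $\KK^m$, lie in $\Ext^1_m(\dK(A),\dK(B)[1])$. Through (\ref{milnor}) they define a class
\[
o(\beta)\in\Ext^2(\dK(A),\dK(B)[1]).
\]
It is independent of the lifts, and vanishes exactly when $\beta$ lifts to $\varprojlim_m\KK^m(A,B)$. It is also independent of the enumeration of the $p_i$, which only selects a cofinal sequence of finite sets. We define
\[
\delta_A=o(\varepsilon_A),\quad\text{where $\varepsilon_A$ is the projection of $\dK(A)$ onto its even part.}
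\]

\begin{lms}\label{delta}
The isomorphism $\alpha$ lifts to $\varprojlim_m\KK^m(A,B)$ if and only if $\alpha\delta_A=\delta_B\alpha$.
\end{lms}

\begin{proof}
Composing lifts shows that $o(\beta'\beta)=\beta'o(\beta)+o(\beta')\beta$. Applying this to $\varepsilon_B\alpha=\alpha\varepsilon_A$, we get
\[
\varepsilon_Bo(\alpha)-o(\alpha)\varepsilon_A=\alpha\delta_A-\delta_B\alpha.
\]
The group containing $o(\alpha)$ is the direct sum of a part going from $\K_1$ to $\K_0$ and a part going from $\K_0$ to $\K_1$. The two components of $o(\alpha)$ are $\varepsilon_Bo(\alpha)$ and $o(\alpha)\varepsilon_A$. So the left side vanishes exactly when $o(\alpha)$ does.
\end{proof}

We now use Section \ref{inf} with $X$ a point. Condition (\ref{qd}) holds by Theorem \ref{taf}. Let $\iota:B\to B_\infty\subseteq D$ be the inclusion. Fix the projection $f$ of Theorem \ref{taf}, with its finite-dimensional algebras $F_n$.

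\begin{props}\label{unique}
Let $\Phi,\Psi:A\to B_\infty$ be unital $*$-homomorphisms which induce $\iota_*\alpha$ on $\K_0$ and have the same class in $\KK^m(A,D)$ for all $m$. Then $\Phi$ and $\Psi$ are unitarily equivalent.
\end{props}

\begin{proof}
Both maps extend coordinatewise to maps $A_\infty\to D_\infty$. By cancellation their restrictions to each $F_n$ are equivalent, so $a\mapsto\Phi(fa)$ and $a\mapsto\Psi(fa)$ are equivalent in $D_\infty$. The projections $\Phi((1-f)p_i)$ and $\Psi((1-f)p_i)$ are infinitesimal relative to $q_i$. Reindex, including witnesses for all these relations. We obtain
\[
\Phi\sim\phi\oplus\rho,\qquad\Psi\sim\psi\oplus\rho,
\]
with $\phi,\psi:A\to J$ and $\rho:A\to D$ equivariant. Since $[q_i]\le2[\rho(p_i)]$, the map $\rho$ is large.

The classes of $\phi$ and $\psi$ agree in $\KK^m(A,D)$, and so in $\KK^m(A,J)$ by Proposition \ref{compare}. Proposition \ref{groth}(i) gives $\phi\oplus\theta\sim\psi\oplus\theta$, and Lemma \ref{absorb} gives $\rho\sim\theta\oplus\rho'$. Hence $\Phi\sim\Psi$. Cutting the implementing contraction by $1_B$ yields a unitary of $B_\infty$.
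\end{proof}

\begin{props}\label{exist}
Let $(\kappa_m)\in\varprojlim_m\KK^m(A,B)$ lift $\alpha$. There is a unital $*$-homomorphism $\varphi:A\to B$ which induces $\alpha$ and satisfies $\iota_*[\varphi]=\iota_*\kappa_m$ in $\KK^m(A,D)$ for all $m$.
\end{props}

\begin{proof}
Choose $*$-homomorphisms $\pi_n:F_n\to B$ inducing the composition of $\K_0(F_n)\to\K_0(A)$ with $\alpha$. Define $\rho:A\to D$ by applying $(\pi_n)$ to $fa$. Let $p\in A$ be a projection, and lift $(1-f)p$ to projections $r_n\in A$. Then
\[
\iota_*\alpha[p]-[\rho(p)]=(\alpha[r_n])_n,
\]
and this class is infinitesimal relative to $\alpha[p]$. So $\rho$ is equivariant and large. If $p\in I_S$, then almost unperforation shows that the displayed class lies in $\K_0(J_S)$. Such projections generate $\K_0(I_S)$.

By Proposition \ref{compare}, $\iota_*\kappa_m-[\rho]$ is the image of a unique element of $\KK^m(A,J)$. By uniqueness these elements are compatible, so Proposition \ref{groth}(ii) writes them as $[\phi]-[\theta]$. Lemma \ref{absorb} gives $\rho\sim\theta\oplus\rho'$. Then $\Phi=\phi\oplus\rho'$ has class $\iota_*\kappa_m$ for every $m$. In particular $[\Phi(1)]=[1_B]$, and after conjugating we may assume that $\Phi$ is a unital map into $B_\infty$.

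Let $\eta:\mathbb{N}\to\mathbb{N}$ tend to infinity. The endomorphism $\eta^*:(x_n)\mapsto(x_{\eta(n)})$ of $D$ is equivariant and fixes $B$. So $\eta^*\Phi$ also has the classes $\iota_*\kappa_m$, and it is unitarily equivalent to $\Phi$ by Proposition \ref{unique}. By \cite[Theorem 4.3]{Ga1}, a map with this property for all such $\eta$ is unitarily equivalent to $\iota\varphi$ for some $*$-homomorphism $\varphi:A\to B$. Finally, $\varphi$ induces $\alpha$ because $\K_*(\iota)$ is injective.
\end{proof}

The results of the introduction now follow.

\begin{proof}{\it (Theorem \ref{class})}
An isomorphism inducing $\alpha$ supplies compatible lifts of $\alpha$, so the condition is necessary by Lemma \ref{delta}.

Conversely, suppose that it holds. The Lemma gives compatible lifts $\kappa_m$. They are invertible by Theorem \ref{uct}, and their inverses are compatible. Apply Proposition \ref{exist} to $(\kappa_m)$ and $(\kappa_m^{-1})$ to get $\varphi:A\to B$ and $\psi:B\to A$. Let $\psi_\infty$ be the map induced by $\psi$ between the sequence algebras of the stabilizations, so that $\psi_\infty\iota_B=\iota_A\psi$. Writing Kasparov products as compositions, we have
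\[
[\iota_A\psi\varphi]=[\psi_\infty][\iota_B\varphi]=[\psi_\infty][\iota_B]\kappa_m=[\iota_A\psi]\kappa_m=[\iota_A]\kappa_m^{-1}\kappa_m=[\iota_A].
\]
By Proposition \ref{unique}, $\psi\varphi$ is approximately unitarily equivalent to $\mathrm{id}_A$. The same holds for $\varphi\psi$ and $\mathrm{id}_B$. Elliott's intertwining argument gives an isomorphism approximately unitarily equivalent to $\varphi$, and it induces $\alpha$.
\end{proof}

\begin{proof}{\it (Corollary \ref{kstar})}
We show that $\Ext^2(\dK(A),\dK(B)[1])=0$. In case (i), every ideal of $A$ is among $I_1,\ldots,I_m$ for large $m$. From then on the equivariance conditions do not change. So the groups $\KK^m(A,B)$ and their subgroups $\Ext^1_m$ are constant, and (\ref{milnor}) applies. In case (ii), $\dK(A)$ is even and $\dK(B)[1]$ is odd.

In case (iii), let $M^m$ be the subdiagram of $\dK(A)$ which agrees with it on subsets of $\{1,\ldots,m\}$ and is zero elsewhere. A maximal chain in the lattice generated by $0,I_1,\ldots,I_m$ filters $M^m$. The successive quotients have the form $P_S\otimes G$, where $G$ is the $\K$-theory of a subquotient of $A$. Each such $G$ embeds in the $\K$-theory of a quotient, and so is torsion-free. Thus $M^m$ is flat, and so is the union $\dK(A)$. By Lazard's theorem, a countable flat diagram is the limit of a sequence of finitely generated projective ones. Its projective dimension is therefore at most one.
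\end{proof}

\begin{proof}{\it (Corollary \ref{af})}
The conditions are well known to be necessary (\cite{El}). Suppose that $A\in\mathcal{C}$ and that $\K_*(A)$ is unperforated. This group has the Riesz decomposition property, so by \cite{El} it is the invariant of a unital A$\mathbb{T}$ algebra $B$ of real rank zero. If $\K_1(A)=0$, we may take $B$ to be AF by \cite{EHS}.

Since $V(B)\cong V(A)$ satisfies (\ref{div}), $B$ has no nonzero elementary subquotient. A separable algebra of real rank zero and finite decomposition rank with this property is $\Z$-stable (\cite{RT}), so $B\in\mathcal{C}$. Unperforation implies that $\K_*(A)/\K_*(I)=\K_*(A/I)$ is torsion-free for every ideal $I$. Hence $A\cong B$ by Corollary \ref{kstar}(iii).
\end{proof}

\end{document}
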